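\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\calclayout

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}

\newcommand{\mN}{{\mathbb N}}
\newcommand{\mZ}{{\mathbb Z}}

\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fu}{{\mathfrak u}}

\newcommand{\ad}{{\rm ad}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}

\title{Freeness of root monoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an affine variety with an action of a connected reductive
group, in characteristic zero. The root monoid of $X$ measures how far
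the isotypic decomposition of the coordinate ring is from being a
grading; Knop proved that its saturation is free. We show that the root
monoid itself is free, with no assumption on the complexity or on the
singularities of $X$. Its basis is that of a root system, and can be
read off from the products with a single simple submodule. As a
consequence, the corresponding torus orbit closures in the moduli
schemes of Alexeev and Brion are affine spaces.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a connected reductive group over an algebraically closed
field $k$ of characteristic zero. By a \emph{$G$-domain}, we mean a
commutative $k$-algebra $R$ which is an integral domain, and on which
$G$ acts rationally by automorphisms. The main example is the algebra of
regular functions on an irreducible $G$-variety. Write
$R=\bigoplus_{\lambda}R_{\lambda}$, where $R_{\lambda}$ is the sum of the
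simple submodules with highest weight $\lambda$. A \emph{tail} of $R$ is
a weight $\lambda+\mu-\nu$ such that the linear span of
$R_{\lambda}\cdot R_{\mu}$ has a non-zero intersection with $R_{\nu}$.
Every tail is a sum of simple roots; the monoid generated by the tails
is the \emph{root monoid} $\cM(R)$.

\medskip

For the coordinate ring of a quasi-affine variety, Knop showed that the
saturation of $\cM(R)$ in the group that it generates is free, its basis
being that of a root system (\cite{K2} Theorem 1.3). This refines the
description of the cone of central valuations as a Weyl chamber, due to
Brion \cite{B1} for spherical varieties and to Knop \cite{K1} in general.
It leaves open whether the saturation is needed. For affine spherical
varieties, the freeness of the root monoid became known as Knop's
conjecture (see \cite{PV}). It was proved by Bravi and Van Steirteghem
\cite{BV} when the monoid of highest weights is free, and by Avdeev and
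Cupit-Foutou \cite{AC1} for all normal multiplicity-free affine
varieties. Both proofs rest on the computation of a tangent space to a
moduli scheme of multiplicity-free varieties. A closely related result
is the smoothness of Demazure embeddings, due to Losev \cite{Lo}.

\medskip

Here we settle the question for all varieties. \emph{The root monoid of
every $G$-domain is free}; more precisely, its indecomposable elements
form a basis of a root system (Theorem \ref{main}). The multiplicities of
$R$ are arbitrary, and $R$ need be neither normal nor finitely
generated. We also locate the elements of this basis: those which are
not simple roots of $G$ occur in the square of any simple submodule with
generic highest weight, and the others occur in the products of that
submodule with $R$ (Proposition \ref{square}). Moreover, the root monoid
does not change under algebraic extensions, e.g., under normalization
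(Corollary \ref{finite}).

\medskip

Alexeev and Brion \cite{AB} gave a geometric meaning to root monoids.
They constructed a moduli scheme for affine $G$-schemes with a prescribed
algebra of highest weight vectors, on which the adjoint torus acts; the
root monoids are the weight monoids of the orbit closures. So these
closures are affine spaces whenever the prescribed algebra is a domain
(Corollary \ref{orbits}). In particular, the irreducible components of
the moduli scheme of multiplicity-free varieties with weight monoid
$\Gamma$ are affine spaces, for every finitely generated $\Gamma$
(Corollary \ref{components}). This property was conjectured by Brion
\cite{B2}, and proved in \cite{AC1} for saturated $\Gamma$.

\medskip

Our arguments do not rely on the above results on root monoids and
valuations; in particular, they yield an elementary proof of the freeness
of the saturation. We start from the local structure theorem of Brion,
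Luna and Vust \cite{BLV}, and we examine the action of the negative root
vectors along a slice. For spherical homogeneous spaces, this amounts to
writing the isotropy Lie algebra as a graph, as Brion did in \cite{B1} in
order to study the valuation cone. We show that the resulting weights
generate the root monoid exactly, in any complexity. Then the Casimir
element restricts the shape of the indecomposable elements, and leaves
only two configurations where two of them make an acute angle. The first
one is ruled out by a parity argument, and the second one by a Serre
relation.

\medskip

A finite set of generators of the root monoid is constructed in Section
1. Section 2 deals with indecomposable elements, one at a time. In
Section 3, we compare two such elements and prove the main theorem. The
applications to moduli schemes are given in Section 4.

\medskip

For root systems, we follow the notation and the tables of \cite{Bo}.

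\section{Generators of root monoids via local structure}

In this section and the next two, we consider a fixed $G$-domain $R$,
with root monoid $\cM=\cM(R)$. Choose a Borel subgroup $B=TU$ of $G$,
where $T$ is a maximal torus and $U$ is the unipotent radical; let $\fg$,
$\fu$ be the Lie algebras of $G$, $U$. Let $\Phi$, $\Phi^+$, $\Delta$ be
the sets of roots, positive roots and simple roots. Fix a non-degenerate
invariant symmetric bilinear form on $\fg$, which induces a rational
positive definite form $(~,~)$ on the weights. Choose root vectors
$e_{\gamma}$ ($\gamma\in\Phi$) such that $e_{\gamma}$ and $e_{-\gamma}$
have scalar product $1$. Then $[e_{\gamma},e_{-\gamma}]$ acts by
$(\lambda,\gamma)$ on the vectors of weight $\lambda$.

The highest weights of $R$ form a monoid, since $R$ is a domain. Let
$\Lambda$ be the group that they generate; then
$\cM\subseteq\Lambda\cap\mN\Delta$. Let $I$ be the set of simple roots
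which are orthogonal to $\Lambda$, and let $\fp$ be the corresponding
standard parabolic subalgebra of $\fg$. Denote by $\Phi_u$ the set of
roots of its nilradical, that is, of positive roots whose support is not
contained in $I$. Note that $\fp$ stabilizes the line spanned by any
$B$-eigenvector in $R$.

We say that a highest weight $\lambda_0$ of $R$ is \emph{generic} if
$(\lambda_0,\alpha)>0$ for all $\alpha\in\Delta\setminus I$. Such weights
exist. Choose one, together with a $B$-eigenvector $f_0\in R$ of weight
$\lambda_0$. Let $A$ be the localization of $R$ at the set of all
$B$-eigenvectors, and let $Z$ be the corresponding localization of $R^U$.
Then $\fg$ acts on $A$ by derivations, and $\fu$ acts locally
nilpotently, with algebra of invariants $Z$. Moreover, $Z$ is the direct
sum of its weight spaces $Z_{\mu}$ ($\mu\in\Lambda$), all of them being
non-zero. Set
$$
x_{\beta}=\frac{e_{-\beta}f_0}{f_0}\in A\qquad(\beta\in\Phi_u).
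$$
We shall use the following version of the local structure theorem of
\cite{BLV}.

\begin{lemma}\label{local}
The algebra $A$ is a polynomial ring over $Z$ in the variables
$x_{\beta}$. Grade it by $\deg(Z)=0$ and $\deg(x_{\beta})=\beta$. Then:

\noindent
(i) Every $\xi\in\fp$ of weight $\gamma$ acts on $A$ with degree
$-\gamma$, and stabilizes the $k$-span of $1$ and the $x_{\beta}$. We have
$e_{\beta}x_{\beta}=(\lambda_0,\beta)\neq 0$.

\noindent
(ii) For every non-zero $f\in A$, homogeneous of degree $\nu$, there
exists a product $u$ of positive root vectors, of total weight $\nu$,
such that $uf$ is a non-zero element of $Z$.
\end{lemma}

\begin{proof}
For $\xi\in\fp$ of weight $\gamma$, we have
$\xi x_{\beta}=[\xi,e_{-\beta}]f_0/f_0$. This is a scalar multiple of
$x_{\beta-\gamma}$ if $\beta-\gamma\in\Phi_u$, a scalar if
$\gamma=\beta$, and zero otherwise.

Write $\Phi_u=\{\beta_1,\ldots,\beta_N\}$, with non-increasing heights,
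and let $A_j$ be the common kernel of $e_{\beta_1},\ldots,e_{\beta_j}$ in
$A$. The subalgebra $A_{j-1}$ contains $x_{\beta_j}$. It is stable under
the locally nilpotent derivation $e_{\beta_j}$, which maps $x_{\beta_j}$
to the non-zero scalar $(\lambda_0,\beta_j)$. Thus, $A_{j-1}$ is a
polynomial ring over $A_j$ in $x_{\beta_j}$. Furthermore, $A_N=Z$.
Indeed, in any simple submodule of $R$, the invariants of the nilradical
of $\fp$ form a simple module for the Levi subalgebra, and this module is
a line by the definition of $I$. This proves the first assertion, and
(i). For (ii), take a product $u$ of maximal length such that $uf\neq 0$;
then $uf\in Z$.
\end{proof}

Let $\pi:A\to Z$ be the projection to degree $0$. This is an algebra
homomorphism; its kernel $\fm$ is generated by the $x_{\beta}$. For
$\beta$, $\beta'$ in $\Phi_u$, we define a derivation $\zeta_{\beta}$ of
$Z$ and an element $q_{\beta,\beta'}$ of $Z$ by
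$$
\zeta_{\beta}(h)=\pi(e_{-\beta}h),\qquad
q_{\beta,\beta'}=\pi(e_{-\beta}x_{\beta'})
=\frac{\pi(e_{-\beta}e_{-\beta'}f_0)}{f_0}.
$$
Since $[e_{-\beta},e_{-\beta'}]f_0\in\fm$, we have
$q_{\beta,\beta'}=q_{\beta',\beta}$. Consider the finite set
$$
\cQ=\{\beta~\vert~\zeta_{\beta}\neq 0\}\cup
\{\beta+\beta'~\vert~q_{\beta,\beta'}\neq 0\}.
$$
It measures the failure of $\fg$ to act homogeneously on $A$, in the
following sense. For $\xi\in\fg$ of weight $\gamma$ and for
$\eta\in\mZ\Delta$, let $\xi^{(\eta)}$ be the homogeneous component of
degree $-\gamma-\eta$ of the derivation $\xi$ of $A$. It is again a
derivation. We extend this notation to all $\xi\in\fg$ by linearity; then
$\xi=\xi^{(0)}$ for $\xi\in\fp$.

\begin{lemma}\label{defects}
Let $\eta\neq 0$. Then $\xi^{(\eta)}\neq 0$ for some $\xi\in\fg$ if and
only if $\eta\in\cQ$.
\end{lemma}

\begin{proof}
Let $\beta\in\Phi_u$. By the Leibniz rule, the map
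$\pi\circ e_{-\beta}^{(\eta)}$ is determined by its values on $Z$ and on
the $x_{\beta'}$. Its restriction to $Z$ is $\zeta_{\beta}$ if
$\eta=\beta$, and zero otherwise. Its value at $x_{\beta'}$ is
$q_{\beta,\beta'}$ if $\eta=\beta+\beta'$, and zero otherwise. Thus,
$\eta\notin\cQ$ if and only if $\pi\circ\xi^{(\eta)}=0$ for all
$\xi\in\fg$.

Assume that this holds. For $e\in\fu$, we have
$e\,\xi^{(\eta)}=\xi^{(\eta)}e+[e,\xi]^{(\eta)}$. By induction, it follows
that $\pi\circ u\circ\xi^{(\eta)}=0$ for every product $u$ of positive
root vectors. So $\xi^{(\eta)}=0$, by Lemma \ref{local} (ii).
\end{proof}

We now compare the grading of $A$ with the isotypic decomposition of $R$.
For $\nu\in\mZ\Delta$, let $R^{\nu}$ be the sum, over all $\lambda$, of
the subspaces of weight $\lambda-\nu$ in $R_{\lambda}$. Then
$R=\bigoplus_{\nu}R^{\nu}$ and $R^0=R^U$. Define linear maps
$\iota_{\eta}:R\to A$ as follows: for $f\in R^{\nu}$, the element
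$\iota_{\eta}(f)$ is the component of degree $\nu-\eta$ of $f$ in $A$.

\begin{proposition}\label{generators}
The monoid $\cM$ is generated by $\cQ$. Moreover, $\iota_{\eta}=0$ unless
$\eta\in\cM$.
\end{proposition}

\begin{proof}
Let $\cN$ be the monoid generated by $\cQ$. The space $R^{\nu}$ is spanned
by the elements $e_{-\gamma_1}\cdots e_{-\gamma_n}h$, where $h\in R^U$ and
the $\gamma_i$ are positive roots with sum $\nu$. Thus, Lemma
\ref{defects} shows that $\iota_{\eta}=0$ unless $\eta\in\cN$. It remains
to prove that $\cM=\cN$.

The map $\iota_0$ commutes with $\fu$ and is the identity on $R^U$, so it
is injective. For $f\in R_{\lambda}$ and $g\in R_{\mu}$, let
$m_{\tau}(f,g)$ be the component of $fg$ in $R_{\lambda+\mu-\tau}$. This
defines a bilinear map $m_{\tau}$, which sends $R^{\nu}\times R^{\nu'}$ to
$R^{\nu+\nu'-\tau}$ and is non-zero exactly when $\tau$ is a tail. Taking
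homogeneous components of $fg$ and of $\xi f$ in $A$, we obtain for all
$\kappa$:
\begin{equation}\label{product}
\sum_{\eta+\tau=\kappa}\iota_{\eta}(m_{\tau}(f,g))
=\sum_{\eta+\eta'=\kappa}\iota_{\eta}(f)\,\iota_{\eta'}(g),
\end{equation}
\begin{equation}\label{action}
\iota_{\kappa}(\xi f)
=\sum_{\eta+\eta'=\kappa}\xi^{(\eta)}\iota_{\eta'}(f).
\end{equation}

As a first step, we show that $\cM\subseteq\cN$. Otherwise, choose a tail
$\kappa\notin\cN$ of minimal height. Then (\ref{product}) reduces to
$\iota_0(m_{\kappa}(f,g))=0$. So $m_{\kappa}=0$, a contradiction.

As a second step, we show that $\iota_{\kappa}=0$ for $\kappa\notin\cM$.
By (\ref{product}) for $\kappa=0$, the image of $\iota_0$ is a subalgebra
$C$ of $A$. It contains $R^U$ and the elements
$e_{-\beta}f_0=f_0x_{\beta}$, so that $A$ is a localization of $C$. Assume
that $\iota_{\kappa}\neq 0$ for some $\kappa\notin\cM$, and choose $\kappa$
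of minimal height. Then (\ref{product}) reduces to
$$
\iota_{\kappa}(m_0(f,g))
=\iota_{\kappa}(f)\,\iota_0(g)+\iota_0(f)\,\iota_{\kappa}(g).
$$
In other words, $\iota_{\kappa}\circ\iota_0^{-1}:C\to A$ is a derivation.
It extends to a derivation of $A$, which kills $R^U$ and the
$f_0x_{\beta}$, and hence is zero. This is a contradiction.

Finally, assume that $\cQ\not\subseteq\cM$, and choose
$\kappa\in\cQ\setminus\cM$ of minimal height. By the second step,
(\ref{action}) reduces to $\xi^{(\kappa)}\iota_0(f)=0$. Thus, every
$\xi^{(\kappa)}$ vanishes on $C$, and hence on $A$. This contradicts Lemma
\ref{defects}.
\end{proof}

\begin{corollary}\label{finite}
Let $R\subseteq R'$ be $G$-domains such that the extension of their
fraction fields is algebraic. Then $\cM(R)=\cM(R')$.
\end{corollary}

\begin{proof}
Every $B$-eigenvector $a$ in the fraction field of $R$ lies in $Z$: the
ideal $\{f\in R~\vert~fa\in R\}$ is non-zero and $B$-stable, so it
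contains a $B$-eigenvector. Now let $h\in R'$ be a $B$-eigenvector of
weight $\mu$, with minimal polynomial $t^n+a_1t^{n-1}+\cdots+a_n$ over
that field. By uniqueness of this polynomial, each non-zero $a_i$ is a
$B$-eigenvector of weight $i\mu$. Thus, $h$ is algebraic over $Z$, and
$n\mu\in\Lambda$.

As a consequence, $R$ and $R'$ yield the same set $I$, and we may use the
same $f_0$ for both. Then the $x_{\beta}$ and the $q_{\beta,\beta'}$ are
the same. Moreover, the derivation $\zeta'_{\beta}$ of $Z'$ extends
$\zeta_{\beta}$. As $Z'$ is algebraic over $Z$, these derivations vanish
simultaneously. So $R$ and $R'$ yield the same set $\cQ$.
\end{proof}

\section{The indecomposable elements of a root monoid}

Let $\Sigma$ be the set of indecomposable elements of $\cM$, that is, of
non-zero elements which are not sums of two non-zero elements. Since
$\cM\subseteq\mN\Delta$, the set $\Sigma$ generates $\cM$; and
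$\Sigma\subseteq\cQ$, by Proposition \ref{generators}. In this section,
we obtain restrictions on a given $\tau\in\Sigma$. Their analogues for
spherical varieties are well known: they are part of the classification
in rank one (see \cite{A}) and of Luna's axioms \cite{Lu}.

We associate with $\tau$ the set
$$
\Psi=\{\beta\in\Phi_u~\vert~\tau-\beta\in\Phi_u\text{ and }
q_{\beta,\tau-\beta}\neq 0\}.
$$
It is stable under $\beta\mapsto\tau-\beta$. We write $\beta'\leq\beta$
if $\beta-\beta'\in\mN\Delta$.

\begin{lemma}\label{casimir}
Assume that $\tau$ is not a simple root. Then:

\noindent
(i) The set $\Psi$ is non-empty.

\noindent
(ii) If $\beta\in\Psi$, $\beta'\in\Phi_u$ and $\beta'\leq\beta$, then
$\beta'\in\Psi$.

\noindent
(iii) If $\beta\in\Psi$, then $\tau-2\beta$ is not a root.
\end{lemma}

\begin{proof}
Let $(a_i)$, $(b_i)$ be dual bases of $\fg$, consisting of weight
vectors. For $f$, $g$ in $A$, set
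$$
\Omega(f,g)=\sum_i (a_if)(b_ig).
$$
This is a symmetric biderivation, and for all $\xi\in\fg$ we have
\begin{equation}\label{invariant}
\xi\,\Omega(f,g)=\Omega(\xi f,g)+\Omega(f,\xi g).
\end{equation}
Note that $\pi\Omega(f,g)=0$ if $f\in\fm^2$. Moreover, Lemma \ref{local}
(i) yields
\begin{equation}\label{values}
\pi\Omega(x_{\beta},x_{\beta'})
=(\lambda_0,\beta+\beta')\,q_{\beta,\beta'},
\qquad
\pi\Omega(x_{\beta},h)=(\lambda_0,\beta)\,\zeta_{\beta}(h)
\quad(h\in Z).
\end{equation}

Let $\Omega^{(\eta)}$ be the component of $\Omega$ which lowers the total
degree by $\eta$. It vanishes unless $\eta\in\cM$, and it satisfies
(\ref{invariant}) for $\xi\in\fu$. We claim that
\begin{equation}\label{leading}
\Omega^{(0)}(x_{\beta},g)=0
\end{equation}
for all $\beta\in\Phi_u$ and $g\in A$. We may assume that $g$ is
homogeneous. Apply a product of positive root vectors, of total weight
$\beta+\deg(g)$, to the left-hand side. This gives a sum of terms
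$\Omega^{(0)}(u'x_{\beta},u''g)$, where the degrees of $u'x_{\beta}$ and
of $u''g$ add up to $0$. If both elements are non-zero, then both have
degree $0$, so that $u'x_{\beta}\in k$. Thus, all terms vanish, and the
claim follows from Lemma \ref{local} (ii).

Now let $\beta\in\Phi_u$, $\gamma\in\Phi^+$ and $\xi=e_{-\gamma}$. Let
$g\in A$ be homogeneous of degree $\tau-\beta-\gamma$, and take the
component of degree $0$ in (\ref{invariant}) for $f=x_{\beta}$. Each term
involves a pair $\xi^{(\eta)}$, $\Omega^{(\eta')}$ with $\eta+\eta'=\tau$.
Since $\tau$ is indecomposable, only $\eta=0$ and $\eta'=0$ contribute.
The left-hand side gives zero, by (\ref{leading}) and since
$\Omega^{(\tau)}(x_{\beta},g)$ has degree $-\gamma$. Using
(\ref{leading}) again, we obtain
\begin{equation}\label{relation}
\pi\Omega(\xi^{(0)}x_{\beta},g)+\pi\Omega(x_{\beta},\xi^{(0)}g)
+\Omega^{(0)}(\xi^{(\tau)}x_{\beta},g)=0.
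\end{equation}
The element $\xi^{(0)}x_{\beta}$ has degree $\beta+\gamma$. So it lies in
$\fm^2$ if $\beta+\gamma$ is not a root. Otherwise, it is congruent modulo
$\fm^2$ to $c_{\beta,\gamma}\,x_{\beta+\gamma}$, where
$$
(\lambda_0,\beta+\gamma)\,c_{\beta,\gamma}
=\pi(e_{\beta+\gamma}e_{-\gamma}x_{\beta})
=[e_{\beta+\gamma},e_{-\gamma}]\,x_{\beta}.
$$
In that case, $c_{\beta,\gamma}$ is a non-zero scalar.

Assume that $\Psi$ is empty. As $\tau\in\cQ$, it follows that
$\tau\in\Phi_u$ and $\zeta_{\tau}\neq 0$. Since $\tau$ is not simple, we
may write $\tau=\beta+\gamma$ with $\beta\in\Phi_u$ and
$\gamma\in\Phi^+$. Apply (\ref{relation}) to $g=h\in Z$. If
$\gamma\notin\Phi_u$, then $\xi h=0$ and $\xi^{(\tau)}=0$. If
$\gamma\in\Phi_u$, then $\xi^{(0)}h\in Zx_{\gamma}+\fm^2$ and
$\xi^{(\tau)}x_{\beta}=q_{\gamma,\beta}=0$. In both cases, the last two
terms of (\ref{relation}) vanish. By (\ref{values}), this gives
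$\zeta_{\tau}(h)=0$ for all $h$, a contradiction. This proves (i).

Next we apply (\ref{relation}) to $g=x_{\beta'}$, where
$\beta+\beta'+\gamma=\tau$. By (\ref{values}) and (\ref{leading}), we
obtain
\begin{equation}\label{skew}
c_{\beta,\gamma}\,q_{\beta+\gamma,\beta'}
+c_{\beta',\gamma}\,q_{\beta,\beta'+\gamma}=0,
\end{equation}
where a term is omitted if one of its indices is not a root. Thus, if
$\beta\in\Phi_u$ and $\beta+\gamma\in\Psi$, then $\beta\in\Psi$. This
implies (ii), since any two comparable positive roots are joined by an
increasing chain of roots whose successive differences are simple.

Finally, let $\beta\in\Psi$ be such that $\gamma=\tau-2\beta$ is a root.
Replacing $\beta$ with $\tau-\beta$ if necessary, we may assume that
$\gamma$ is positive. Then (\ref{skew}) for $\beta'=\beta$ reads
$2c_{\beta,\gamma}\,q_{\beta,\tau-\beta}=0$, which is absurd. This proves
(iii).
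\end{proof}

We now draw the combinatorial consequences of this lemma. Write
$\tau=\sum_{\alpha\in\Delta}n_{\alpha}\alpha$, and set
$$
\Delta(\tau)=\supp(\tau)\setminus I.
$$
Since $\tau$ is orthogonal to $I$, it is determined by the $n_{\alpha}$
for $\alpha\in\Delta(\tau)$. For the same reason, every connected
component of $\supp(\tau)$ meets $\Delta(\tau)$, and every root of $I$
which is adjacent to $\supp(\tau)$ belongs to it. In other words,
\emph{$\supp(\tau)$ is the union of those connected components of
$\Delta(\tau)\cup I$ which meet $\Delta(\tau)$}.

If $\tau$ is not simple, then $\Delta(\tau)\subseteq\Psi$ by Lemma
\ref{casimir} (i) and (ii). Thus, for every $\alpha\in\Delta(\tau)$,
\begin{equation}\label{node}
\tau-\alpha\in\Phi^+\quad\text{and}\quad\tau-2\alpha\notin\Phi.
\end{equation}
It follows that $(\alpha,\tau-\alpha)\leq 0$ unless $\tau=2\alpha$; and
if this inequality is strict, then $\tau$ is a root.

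\begin{proposition}\label{shapes}
Let $\tau\in\Sigma$.

\noindent
(i) If $\tau$ is neither a root nor twice a simple root, then
$\langle\tau,\alpha^{\vee}\rangle=2$ for all $\alpha\in\Delta(\tau)$.

\noindent
(ii) If $\Delta(\tau)=\{\alpha\}$, then either $\tau=2\alpha$, or
$\langle\tau,\alpha^{\vee}\rangle\in\{1,2\}$.

\noindent
(iii) If $\Delta(\tau)$ has at least two elements, then one of the
following holds:
\begin{itemize}
\item[(a)] $\tau=\alpha+\alpha'$ and $\Delta(\tau)=\{\alpha,\alpha'\}$.
\item[(b)] $\supp(\tau)$ has type $A_n$ or $B_n$ with $n\geq 3$,
$\tau=\alpha_1+\cdots+\alpha_n$, and
$\Delta(\tau)=\{\alpha_1,\alpha_n\}$.
\item[(c)] $\supp(\tau)$ has type $C_n$ with $n\geq 3$,
$\tau=\alpha_1+2\alpha_2+\cdots+2\alpha_{n-1}+\alpha_n$, and
$\Delta(\tau)=\{\alpha_1,\alpha_2\}$.
\end{itemize}
\end{proposition}

\begin{proof}
The preceding remarks prove (i), as well as the upper bound in (ii). The
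lower bound holds because $(\tau,\tau)=n_{\alpha}(\tau,\alpha)$.

For (iii), let $\alpha\neq\alpha'$ be in $\Delta(\tau)$. First assume that
$\tau$ is not a root, and that $\tau\neq\alpha+\alpha'$. By (i), the root
$\beta=\tau-\alpha$ is orthogonal to $\alpha$, and
$\langle\beta,\alpha'^{\vee}\rangle\geq 2$. As $\beta\neq\alpha'$, it
follows that $\beta$ is long, $\alpha'$ is short, and $\beta-2\alpha'$ is
a positive root; in particular, $n_{\alpha'}\geq 2$. Likewise, $\alpha$ is
short and $n_{\alpha}\geq 2$. So the support of $\beta$ contains two short
simple roots. This excludes the type $G_2$, whence
$(\beta,\beta)=2(\alpha,\alpha)$ and $(\tau,\tau)=3(\alpha,\alpha)$. On
the other hand, (i) gives
$$
(\tau,\tau)=\sum_{\gamma\in\Delta(\tau)}n_{\gamma}(\gamma,\gamma)
\geq 4(\alpha,\alpha),
$$
a contradiction.

Now assume that $\tau$ is a root, and work in the irreducible root system
generated by its support. In type $G_2$, the only root from which both
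simple roots can be subtracted is $\alpha_1+\alpha_2$, and we are in case
(a). In the other types, we have for all $\gamma\in\Delta(\tau)$:
$$
2(\tau,\gamma)=(\tau,\tau)+(\gamma,\gamma)-(\tau-\gamma,\tau-\gamma)
\geq 0.
$$
Thus, $\tau$ is dominant: it is the highest root or the highest short
root. By (\ref{node}), there are at least two simple roots $\gamma$ such
that $\tau-\gamma$ is a root. For the highest root, this happens only in
type $A_n$, with $\gamma=\alpha_1,\alpha_n$. For the highest short root,
these $\gamma$ are $\alpha_1,\alpha_n$ in type $B_n$; $\alpha_1,\alpha_2$
in type $C_n$; and $\alpha_3,\alpha_4$ in type $F_4$.

It remains to exclude the last case, where
$\tau=\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$. There, the root
$\beta=\alpha_2+2\alpha_3$ lies in $\Phi_u$, and
$\beta\leq\tau-\alpha_4\in\Psi$. So $\beta\in\Psi$ by Lemma \ref{casimir}
(ii). But $\tau-\beta=\alpha_1+\alpha_2+\alpha_3+2\alpha_4$ is not a
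root.
\end{proof}

The sums of two simple roots require explicit formulas. For
$\alpha\in\Delta\setminus I$, let $F_{\alpha}$ be the multiple of
$e_{-\alpha}$ such that $[e_{\alpha},F_{\alpha}]=\alpha^{\vee}$, and set
$$
y_{\alpha}=
\frac{F_{\alpha}f_0}{\langle\lambda_0,\alpha^{\vee}\rangle f_0},
\qquad
\delta_{\alpha}=\pi\circ F_{\alpha}\vert_Z.
$$
These are non-zero scalar multiples of $x_{\alpha}$ and of
$\zeta_{\alpha}$. In particular, $\delta_{\alpha}\neq 0$ if and only if
$\alpha\in\cM$. We have $e_{\alpha}y_{\alpha}=1$, whereas the other simple
root vectors kill $y_{\alpha}$ and commute with $F_{\alpha}$. It follows
that $F_{\alpha}h-\langle\mu,\alpha^{\vee}\rangle y_{\alpha}h$ (for
$h\in Z_{\mu}$) and $F_{\alpha}y_{\alpha}+y_{\alpha}^2$ are killed by all
simple root vectors, that is, they lie in $Z$. Thus,
\begin{equation}\label{lowering}
F_{\alpha}h=\langle\mu,\alpha^{\vee}\rangle\,y_{\alpha}h
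+\delta_{\alpha}(h)\quad(h\in Z_{\mu}),
\qquad
F_{\alpha}y_{\alpha}=-y_{\alpha}^2+w_{\alpha},
\end{equation}
where $w_{\alpha}\in Z_{-2\alpha}$ is a non-zero scalar multiple of
$q_{\alpha,\alpha}$. Note also that $\pi(F_{\alpha'}y_{\alpha})$ is a
positive rational multiple of $q_{\alpha,\alpha'}$, for every
$\alpha'\in\Delta\setminus I$.

\begin{lemma}\label{parity}
Let $\alpha$, $\alpha'$ be simple roots.

\noindent
(i) If $2\alpha\in\Sigma$, then $\alpha^{\vee}$ takes even values on
$\Lambda$.

\noindent
(ii) If $\alpha$, $\alpha'$ are orthogonal and $\alpha+\alpha'\in\Sigma$,
then $\alpha^{\vee}$ and $\alpha'^{\vee}$ coincide on $\Lambda$.
\end{lemma}

\begin{proof}
(i) We have $\alpha\notin I$, $\delta_{\alpha}=0$, and
$w=w_{\alpha}\neq 0$. For $f\in A$, set
$$
\hat f=\sum_{j\geq 0}\pi(F_{\alpha}^jf)\,\frac{t^j}{j!}\in Z[[t]].
$$
This defines an algebra homomorphism which takes $F_{\alpha}$ to $d/dt$.
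Let $h\in R$ be a $B$-eigenvector of weight $\mu$; put
$n=\langle\mu,\alpha^{\vee}\rangle$ and $y=y_{\alpha}$. By
(\ref{lowering}), the series $\hat y$, $\hat w$, $\hat h$ satisfy
$$
\frac{d\hat y}{dt}=\hat w-\hat y^2,\qquad
\frac{d\hat w}{dt}=-4\hat y\hat w,\qquad
\frac{d\hat h}{dt}=n\hat y\hat h,
$$
with initial values $0$, $w$, $h$. The unique formal solution is
$$
\hat y=\frac{wt}{1+wt^2},\qquad
\hat w=\frac{w}{(1+wt^2)^2},\qquad
\hat h=h\,(1+wt^2)^{n/2}.
$$
But $\hat h$ is a polynomial, as $F_{\alpha}$ is locally nilpotent on $R$.
So $n$ is even.

(ii) Neither root lies in $I$, and $q_{\alpha,\alpha'}\neq 0$ since
$\alpha+\alpha'\in\cQ$ is not a root. Moreover, $\delta_{\alpha}$ or
$\delta_{\alpha'}$ vanishes, since $\alpha+\alpha'$ is indecomposable. So
(\ref{lowering}) gives for $h\in Z_{\mu}$:
$$
\pi(F_{\alpha'}F_{\alpha}h)
=\langle\mu,\alpha^{\vee}\rangle\,h\,\pi(F_{\alpha'}y_{\alpha}),
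\qquad
\pi(F_{\alpha}F_{\alpha'}h)
=\langle\mu,\alpha'^{\vee}\rangle\,h\,\pi(F_{\alpha}y_{\alpha'}).
$$
As $F_{\alpha}$ and $F_{\alpha'}$ commute, the restrictions of
$\alpha^{\vee}$ and $\alpha'^{\vee}$ to $\Lambda$ are proportional. Both
take the value $2$ at $\alpha+\alpha'$, so they are equal.
\end{proof}

\section{The basis of a root monoid}

We keep the notation of the previous sections, and set
$\tau^{\vee}=2\tau/(\tau,\tau)$ for $\tau\in\Sigma$. We can now state our
main result.

\begin{theorem}\label{main}
For every $G$-domain $R$, the set $\Sigma$ is a basis of a reduced root
system, and the $\tau^{\vee}$ ($\tau\in\Sigma$) take integral values on
$\Lambda$. In particular, the root monoid $\cM(R)$ is free.
\end{theorem}

\begin{proof}
We first check that $\tau^{\vee}$ is integral on $\Lambda$. This is clear
if $\tau$ is a root, and follows from Lemma \ref{parity} (i) if $\tau$ is
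twice a simple root. In the other cases, choose $\alpha\in\Delta(\tau)$.
By Proposition \ref{shapes}, either $\Delta(\tau)=\{\alpha\}$, or $\tau$
is a sum of two orthogonal simple roots. So the restrictions of
$\tau^{\vee}$ and $\alpha^{\vee}$ to $\Lambda$ are proportional: in the
first case because $\Lambda$ is orthogonal to $I$, and in the second case
by Lemma \ref{parity} (ii). Both take the value $2$ at $\tau$, and hence
they are equal.

The main point is to show that $(\sigma,\tau)\leq 0$ for any two distinct
elements $\sigma$, $\tau$ of $\Sigma$. We begin with a reduction to two
configurations.

\begin{lemma}\label{acute}
Let $\sigma$, $\tau$ be distinct elements of $\Sigma$ such that
$(\sigma,\tau)>0$. Then, after exchanging $\sigma$ and $\tau$ if
necessary, there exist simple roots $\alpha$, $\alpha'$ such that
$$
\langle\alpha',\alpha^{\vee}\rangle=-1,\qquad
\tau=\alpha+\alpha',\qquad \sigma\in\{\alpha,2\alpha\}.
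$$
\end{lemma}

\begin{proof}
We use Proposition \ref{shapes} throughout; in particular,
$\Delta(\sigma)$ and $\Delta(\tau)$ have at most two elements.

We claim that these sets are distinct. Otherwise, $\sigma$ and $\tau$ have
the same support. If $\Delta(\tau)$ has two elements, then $\sigma=\tau$,
since each weight in Proposition \ref{shapes} (iii) is determined by its
support. If $\Delta(\tau)=\{\alpha\}$, then $\sigma$ and $\tau$ are
proportional. Either both lie in $\{\alpha,2\alpha\}$, or their pairings
with $\alpha^{\vee}$ lie in $\{1,2\}$. So one of them is twice the other,
and is decomposable. This proves the claim.

Neither element is a sum of two orthogonal simple roots. For if $\tau$,
say, is such a sum $\alpha+\alpha'$, then Lemma \ref{parity} (ii) yields
$\langle\sigma,\alpha^{\vee}\rangle=\langle\sigma,\alpha'^{\vee}\rangle>0$.
Hence $\Delta(\sigma)=\{\alpha,\alpha'\}$, contrary to the claim.

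If both $\Delta(\sigma)$ and $\Delta(\tau)$ have two elements, it follows
that $\sigma$ and $\tau$ are roots. As $(\sigma,\tau)>0$, so is
$\tau-\sigma$. But $\tau-\sigma$ has coefficients of both signs, by the
claim. So we may assume that $\Delta(\sigma)=\{\alpha\}$. Then
$(\tau,\alpha)>0$, so that $\alpha\in\Delta(\tau)$. Thus, $\Delta(\tau)$
has two elements, and $\tau$ is a root. Recall that $\supp(\sigma)$ is the
connected component of $\alpha$ in $\{\alpha\}\cup I$.

Suppose that $\tau$ is in case (b). In type $B_n$ we have
$(\tau,\alpha_n)=0$, and in type $A_n$ we may reverse the numbering; so we
may assume that $\alpha=\alpha_1$. Then $\sigma$ has support
$\{\alpha_1,\ldots,\alpha_{n-1}\}$ and is orthogonal to
$\alpha_2,\ldots,\alpha_{n-1}$. Hence it is a positive integral multiple
of
$$
(n-1)\alpha_1+(n-2)\alpha_2+\cdots+\alpha_{n-1}.
$$
It follows that $\langle\sigma,\alpha_1^{\vee}\rangle\geq n\geq 3$, which
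contradicts Proposition \ref{shapes} (ii).

Suppose that $\tau$ is in case (c). In the usual coordinates,
$\tau=\varepsilon_1+\varepsilon_2$ is orthogonal to $\alpha_1$, so that
$\alpha=\alpha_2=\varepsilon_2-\varepsilon_3$. Then $\sigma$ has support
$\{\alpha_2,\ldots,\alpha_n\}$ and is orthogonal to
$\alpha_3,\ldots,\alpha_n$. Hence it is a positive integral multiple of
$2\varepsilon_2$, and Proposition \ref{shapes} (ii) forces
$\sigma=2\varepsilon_2$. But then $\sigma-2\alpha=2\varepsilon_3$ is a
root, which contradicts (\ref{node}).

Therefore, $\tau=\alpha+\alpha'$ for a simple root $\alpha'$ adjacent to
$\alpha$. Since $(\tau,\alpha)>0$, we have
$\langle\alpha',\alpha^{\vee}\rangle=-1$. No root of $I$ is adjacent to
$\alpha$, so that $\sigma$ equals $\alpha$ or $2\alpha$.
\end{proof}

In the situation of Lemma \ref{acute}, we have $\tau\in\Lambda$ and
$\langle\tau,\alpha^{\vee}\rangle=1$. Thus, $\sigma\neq 2\alpha$ by Lemma
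\ref{parity} (i). The case where $\sigma=\alpha$ is excluded by

\begin{lemma}\label{serre}
Let $\alpha$, $\alpha'$ be simple roots such that
$\langle\alpha',\alpha^{\vee}\rangle=-1$ and $\alpha+\alpha'\in\Sigma$.
Then $\alpha\notin\cM$.
\end{lemma}

\begin{proof}
By Lemma \ref{casimir} (i), neither root lies in $I$, and
$q_{\alpha,\alpha'}\neq 0$. If $\alpha'\in\cM$, the assertion follows from
the indecomposability of $\alpha+\alpha'$. So we assume that
$\delta_{\alpha'}=0$, and we have to show that $\delta_{\alpha}=0$.

Write $F$, $F'$, $y$, $y'$, $\delta$ for $F_{\alpha}$, $F_{\alpha'}$,
$y_{\alpha}$, $y_{\alpha'}$, $\delta_{\alpha}$, and set
$a=-\langle\alpha,\alpha'^{\vee}\rangle>0$. We have
$$
e_{\alpha}F'y=0,\qquad e_{\alpha'}F'y=ay,\qquad
e_{\alpha}Fy'=y',\qquad e_{\alpha'}Fy'=0.
$$
It follows that the element
$$
v=F'y+aFy'-ayy'
$$
is killed by all simple root vectors, and hence lies in
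$Z_{-\alpha-\alpha'}$. In particular,
\begin{equation}\label{v}
v=\pi(F'y)+a\,\pi(Fy').
\end{equation}
This is a positive rational multiple of $q_{\alpha,\alpha'}$, so that
$v\neq 0$. Set
$$
r=\pi(F^2y'),\qquad s=\pi(FF'y).
$$
Applying $\pi\circ F$ to the definition of $v$, we obtain
\begin{equation}\label{deltav}
\delta(v)=s+ar.
\end{equation}

Now let $h$ be a non-zero element of $Z_{\mu}$; it is invertible in $Z$.
Set $n=\langle\mu,\alpha^{\vee}\rangle$,
$n'=\langle\mu,\alpha'^{\vee}\rangle$, and
$z=\delta(h)/h\in Z_{-\alpha}$. The logarithmic derivative
$d(\xi)=(\xi h)/h$ satisfies
$d([\xi,\xi'])=\xi\,d(\xi')-\xi'd(\xi)$. Moreover, $d(F)=ny+z$ and
$d(F')=n'y'$, by (\ref{lowering}). Thus, the Serre relation
$[F,[F,F']]=0$ yields
\begin{equation}\label{cubic}
n'F^2y'+(F'F-2FF')(ny+z)=0.
\end{equation}
We apply $\pi$ to this identity. The map $\pi\circ F'$ kills $Z$ and
$\fm^2$. Since $Fy=-y^2+w_{\alpha}$, it follows that $\pi(F'Fy)=0$. Since
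$Fz=-2yz+\delta(z)$ and $F'z=ay'z$, we also have
$$
\pi(F'Fz-2FF'z)=-2z\,\pi(F'y)-2az\,\pi(Fy')=-2vz,
$$
by (\ref{v}). So (\ref{cubic}) gives
\begin{equation}\label{master}
n'r-2ns=2v\,\frac{\delta(h)}{h}.
\end{equation}

We first take $h=v$. Then $n=-1$ and $n'=a-2$. By (\ref{deltav}), the
identity (\ref{master}) reads $(a-2)r+2s=2(s+ar)$, that is, $(a+2)r=0$.
Thus, $r=0$. Next we take $h=f_0$. Then $\delta(h)=0$ and $n>0$, whence
$s=0$. Now (\ref{master}) shows that $\delta(h)=0$ for all $h$.
\end{proof}

We have proved that distinct elements of $\Sigma$ have non-positive
scalar products. As $\Sigma$ is contained in an open half-space, it is
linearly independent (\cite{Bo} V.3.5). So $\cM$ is free with basis
$\Sigma$. Finally, the numbers $\langle\sigma,\tau^{\vee}\rangle$
($\sigma,\tau\in\Sigma$) are integers, and are non-positive for
$\sigma\neq\tau$. Since the Gram matrix of $\Sigma$ is positive definite,
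they form the Cartan matrix of a reduced root system with basis $\Sigma$.
\end{proof}

Every element of $\Sigma$ is a tail, since it is indecomposable. The next
result tells in which products it occurs.

\begin{proposition}\label{square}
Let $V$ be any simple submodule of $R$ with generic highest weight
$\lambda_0$, and let $\tau\in\Sigma$.

\noindent
(i) If $\tau$ is not a simple root, then the span of $V\cdot V$ contains
a simple module with highest weight $2\lambda_0-\tau$.

\noindent
(ii) If $\tau$ is a simple root, then $R$ has a simple submodule $V'$,
with highest weight $\mu$, such that the span of $V\cdot V'$ contains a
simple module with highest weight $\lambda_0+\mu-\tau$.
\end{proposition}

\begin{proof}
We may take for $f_0$ a highest weight vector of $V$.

(i) By Lemma \ref{casimir}, we have $\tau=\beta+\beta'$ with
$q_{\beta,\beta'}\neq 0$. Set $f=e_{-\beta}f_0$, $g=e_{-\beta'}f_0$, and
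$$
p=\Omega(f,g)-(\lambda_0,\lambda_0)fg.
$$
Then $p$ has weight $2\lambda_0-\tau$, and lies in the span of $V\cdot V$.
It has no component in $R_{2\lambda_0}$, because the $G$-endomorphism
$\sum_i a_i\otimes b_i$ of $V\otimes V$ acts by $(\lambda_0,\lambda_0)$ on
the Cartan component. On the other hand, (\ref{values}) gives
$$
\pi(p)=(\lambda_0,\tau)\,f_0^2\,q_{\beta,\beta'}\neq 0.
$$
So there is a tail $\kappa\neq 0$ such that the component $p_{\kappa}$ of
$p$ in $R_{2\lambda_0-\kappa}$ satisfies $\pi(p_{\kappa})\neq 0$. But
$p_{\kappa}\in R^{\tau-\kappa}$, so that
$\pi(p_{\kappa})=\iota_{\tau-\kappa}(p_{\kappa})$. By Proposition
\ref{generators}, it follows that $\tau-\kappa\in\cM$. Thus,
$\kappa=\tau$.

(ii) Write $\tau=\alpha$. Then $\delta_{\alpha}(h)\neq 0$ for some
$B$-eigenvector $h\in R$. Let $\mu$ be its weight, and $V'$ the submodule
that it generates. By (\ref{lowering}), the $B$-eigenvector
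$f_0\,\delta_{\alpha}(h)$ is a linear combination of
$f_0\,(F_{\alpha}h)$ and $(F_{\alpha}f_0)\,h$.
\end{proof}

\medskip

\noindent
{\sl Example.} Let $G=\SL(2)$, with simple root $\alpha$. The
$B$-eigenvectors of $R$ are classically called covariants, and $j\alpha$
is a tail exactly when the $j$-th transvectant of some pair of covariants
is non-zero. By Theorem \ref{main} and Proposition \ref{generators}, the
root monoid is $0$, $\mN\alpha$ or $2\mN\alpha$; the monoid generated by
$2\alpha$ and $3\alpha$, whose saturation is free, does not occur. Thus,
if the Jacobians of all pairs of covariants vanish, then so do all
transvectants of odd index. If moreover one covariant of positive order
has zero Hessian, then all transvectants of positive index vanish, by
Proposition \ref{square}.

\medskip

\noindent
{\sl Remark.} Theorem \ref{main} fails for reduced algebras with zero
divisors. Indeed, let $G=\SL(3)$. The root monoid of $\SL(3)/\SO(3)$ is
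generated by $2\alpha_1$ and $2\alpha_2$, and that of $\SL(3)/\SL(2)$ by
$\alpha_1+\alpha_2$. So the root monoid of the disjoint union of these
varieties is generated by three elements in a plane, all of them
indecomposable.

\section{Orbit closures in moduli schemes of affine varieties}

In this section, we consider an irreducible affine $T$-variety $Y$ such
that all weights of $k[Y]$ are dominant, with finite multiplicities. Let
$V(\lambda)$ be the simple $G$-module with highest weight $\lambda$.
Choosing highest weight vectors, we identify $k[Y]$ with the space of
$U$-invariants in the $G$-module
$$
\bigoplus_{\lambda}k[Y]_{\lambda}\otimes V(\lambda).
$$
We shall need the following results of Alexeev and Brion \cite{AB}.

The $G$-equivariant commutative algebra structures on this module which
extend that of $k[Y]$ are parametrized by an affine scheme of finite type
${\rm M}_Y$ (Theorems 1.12 and 2.7, Proposition 2.10). The adjoint torus
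$T_{\ad}$ acts on ${\rm M}_Y$ by rescaling each component $m_{\tau}$ of
the multiplication by the character $-\tau$ (Proposition 2.11). The orbit
closure of a closed point $R$, with its reduced structure, is isomorphic
to $\Spec\,k[\cM(R)]$ as a $T_{\ad}$-variety (Proposition 2.13). Finally,
let $Y=\Spec\,k[\Gamma]$ for a finitely generated monoid $\Gamma$ of
dominant weights. Then ${\rm M}_Y$, also denoted by ${\rm M}_{\Gamma}$,
contains only finitely many $T_{\ad}$-orbits (Corollary 3.4).

By Knop's theorem, the normalizations of the orbit closures in
${\rm M}_Y$ are affine spaces (\cite{AB} Corollary 2.14). In fact, there
is no need to normalize.

\begin{corollary}\label{orbits}
Every $T_{\ad}$-orbit closure in ${\rm M}_Y$, with its reduced structure,
is an affine space. The torus $T_{\ad}$ acts on it linearly, and the
weights of the coordinates form a basis of a root system.
\end{corollary}

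\begin{proof}
Let $R$ be a closed point of ${\rm M}_Y$. The product of two non-zero
$G$-stable ideals of $R$ is non-zero, since each of them contains a
non-zero element of the domain $R^U=k[Y]$. Now $R$ is finitely generated,
and its minimal primes are $G$-stable because $G$ is connected. As a
product of powers of these primes vanishes, one of them is zero. Thus,
$R$ is a $G$-domain, and Theorem \ref{main} shows that $k[\cM(R)]$ is a
polynomial ring in variables indexed by $\Sigma$.
\end{proof}

Since ${\rm M}_{\Gamma}$ has finitely many orbits, each of its irreducible
components is an orbit closure. This gives

\begin{corollary}\label{components}
Let $\Gamma$ be any finitely generated monoid of dominant weights. Then
the irreducible components of ${\rm M}_{\Gamma}$, with their reduced
structure, are affine spaces.
\end{corollary}

The reduced structure cannot be dispensed with: Avdeev and Cupit-Foutou
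\cite{AC2} found saturated monoids $\Gamma$ for which ${\rm M}_{\Gamma}$
is a non-reduced point.

\end{document}
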